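\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E\,}
\newcommand{\EE}{\mathcal E}
\newcommand{\dd}{\mathbf d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ee}{\varepsilon}

\begin{document}

\title[Markov type and nonnegative curvature]{Nonnegatively curved Alexandrov spaces have Markov type 2 with constant 1}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Alexandrov space of nonnegative curvature, of finite or infinite dimension, has Markov type $2$ with constant $1$. This answers a question of A.~Andoni, A.~Naor and O.~Neiman. The previous general bound was $2.08\dots$, and the value $1$ was known for special classes, such as compact flat manifolds and quotients of compact Lie groups.

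Together with a theorem of S.-I.~Ohta and M.~Pichot, our result shows that a complete geodesic space is nonnegatively curved if and only if its Markov type $2$ constant equals $1$. In particular, this property passes from a complete geodesic space to the target of any submetry.
\end{abstract}

\maketitle

\section{Introduction}

For a metric space $X$ and $T\in\N$, let $M_2(X,T)$ be the Markov type $2$ constant of $X$ at time $T$, and let $M_2(X)=\sup_T M_2(X,T)$; see Definition \ref{DefMT}. We have $M_2(X)\ge M_2(X,1)=1$ as soon as $X$ has two points, which we assume throughout.

Markov type goes back to the work of Ball \cite{Ball} on extension of Lipschitz maps, where it is also shown that $M_2=1$ for Hilbert spaces. Naor, Peres, Schramm and Sheffield \cite{NPSS} established Markov type $2$ for $L_p$ with $2\le p<\infty$, for trees and for hyperbolic groups.

Ohta and Pichot \cite{OP} proved that a geodesic space with $M_2(X)=1$ has nonnegative curvature in the sense of Alexandrov. In the opposite direction, Ohta \cite{Ohta} proved that a nonnegatively curved space satisfies $M_2(X,T)\le1$ whenever $T$ is a power of $2$, and deduced that $M_2(X)\le\sqrt6$. An argument of Naor and Peres included in \cite{Ohta} gives $1+\sqrt2$. Andoni, Naor and Neiman \cite{ANN} lowered the bound to $2.08\dots$ and suggested that the true value might be $1$.

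\begin{question}[\cite{ANN}; see {\cite[Question 1.1]{Z1}}]\label{Quest}
Does nonnegative curvature in the sense of Alexandrov imply $M_2(X)=1$?
\end{question}

The closest earlier results are due to Zolotov. In \cite{Z1} he showed that Markov type constants do not increase under finite-sheeted coverings, quotients by finite groups and passage to Wasserstein spaces. He concluded that $M_2=1$ for compact flat manifolds. In \cite{Z2} he extended this conclusion to quotients of connected compact bi-invariant Lie groups, including round spheres. These proofs work by lifting to a Euclidean space. The spaces they reach satisfy the tree comparisons of Lebedeva, Petrunin and Zolotov \cite{LPZ}, which for Riemannian manifolds impose the Ma--Trudinger--Wang condition in addition to nonnegative curvature.

We answer Question \ref{Quest} in full.

\begin{theorem}\label{Main}
Let $X$ be an Alexandrov space of nonnegative curvature. Then $M_2(X)=1$. That is, for every stationary reversible Markov chain $\{Z_t\}_{t=0}^\infty$ on a finite set $S$, every $f:S\to X$ and every $T\in\N$,
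$$\E d^2(f(Z_0),f(Z_T))\le T\,\E d^2(f(Z_0),f(Z_1)).$$
\end{theorem}

Neither finite dimension nor local compactness is assumed. Thus Theorem \ref{Main} covers all complete Riemannian manifolds of nonnegative sectional curvature, all convex hypersurfaces, and the examples of \cite{Z1,Z2} mentioned above. It combines three statements: Proposition \ref{Even} for even $T$, Proposition \ref{OddLarge} for odd $T\ge5$, and Proposition \ref{Three} for $T=3$.

With the theorem of Ohta and Pichot we obtain a probabilistic description of nonnegative curvature.

\begin{corollary}\label{Char}
A complete geodesic space $X$ has nonnegative curvature in the sense of Alexandrov if and only if $M_2(X)=1$.
\end{corollary}

A map $\chi:X\to Y$ is a \emph{submetry} if it sends every closed ball $B(x,r)$ onto the closed ball $B(\chi(x),r)$. Locally isometric coverings of geodesic spaces are examples. Zolotov \cite[Section 7]{Z1} conjectured that $M_2(Y)\le M_2(X)$ for submetries with finite fibres, and showed that this inequality can fail for coverings with infinitely many sheets. When $X$ is complete and geodesic with $M_2(X)=1$, the inequality holds with no finiteness assumption.

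\begin{corollary}\label{Subm}
Let $X$ be a complete geodesic space with $M_2(X)=1$, and let $\chi:X\to Y$ be a submetry. Then $M_2(Y)=1$.
\end{corollary}

Let us describe the proof of Theorem \ref{Main}. For even $T$ we run two martingales, made of iterated barycenters, from the two ends of the walk until they meet. By reversibility, no step of these martingales has more energy than a step of the walk. This is a nonlinear relative of the forward and backward martingales of \cite{NPSS}; for martingales defined by barycenters see Sturm \cite{SturmMart}.

For odd $T$ one step is left over. It can be placed at either end of the walk, and the first order errors of the two placements cancel. What remains is a second order error for two measures attached to the ends of a geodesic. Configurations of this shape are called bipolar in \cite{LPZ}, where it is shown that nonnegative curvature alone does not give the Euclidean comparison for them. Our main tool, Proposition \ref{Bipolar}, is a weaker estimate that holds in every nonnegatively curved space. Its constant is small enough for $T\ge5$. The case $T=3$ needs one more argument.

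\subsection*{Organization of the paper}
Section \ref{SecPrel} fixes notation and lists the facts from Alexandrov geometry that we use. Section \ref{SecEven} contains two lemmas on barycenters and the case of even times. The bipolar inequality is proved in Section \ref{SecBip}. Section \ref{SecOdd} applies it to odd times $T\ge5$. Section \ref{SecThree} treats $T=3$ and completes the proof of Theorem \ref{Main}. The corollaries are proved in Section \ref{SecCor}.

\section{Definitions, preliminaries and notation}\label{SecPrel}

All Markov chains $\{Z_t\}_{t=0}^\infty$ are stationary and reversible and have a finite state space $S$. We discard states of probability zero.

\begin{notation}
For maps $f,h:S\to X$ and $n\ge0$ put
$$\EE_n(f,h)=\E d^2(f(Z_0),h(Z_n)),\qquad \dd(f,h)=\EE_0(f,h)^{1/2}.$$
For $s\in S$ let $\mu^f_s$ be the law of $f(Z_1)$ given $Z_0=s$.
\end{notation}

Reversibility gives $\EE_n(f,h)=\EE_n(h,f)$. It also shows that $\mu_s^f$ is the law of $f(Z_0)$ given $Z_1=s$. The metric $\dd$ makes $X^S$ a product of rescaled copies of $X$.

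\begin{definition}\label{DefMT}
The constant $M_2(X,T)$ is the infimum of all $K>0$ such that $\EE_T(f,f)\le K^2T\,\EE_1(f,f)$ for all chains and all maps $f:S\to X$. We put $M_2(X)=\sup_{T\in\N}M_2(X,T)$.
\end{definition}

By an \emph{Alexandrov space} we mean a complete length space of nonnegative curvature. Geodesics are minimizing and have constant speed. We write $T_z$ for the tangent cone at $z$, with distance $|v-w|$ and scalar product $\ip vw=|v||w|\cos\angle(v,w)$. Given a geodesic from $z$ to $x$, we denote by $\log_zx\in T_z$ the vector of length $d(z,x)$ tangent to it. When the geodesic is not specified, any choice is allowed.

For a finitely supported nonnegative measure $\mu$ put
$$\Psi_\mu(z)=\int d^2(x,z)\,d\mu(x).$$
A minimum point of $\Psi_\mu$ is called a \emph{barycenter} of $\mu$. We will often use the identity
\begin{equation}\label{EPsi}
\EE_1(f,h)=\E\Psi_{\mu^f_{Z_0}}(h(Z_0)).
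\end{equation}

The following facts hold in Alexandrov spaces of any dimension; see \cite{AKP}.

\begin{enumerate}
\item[(A1)] If $\gamma:[0,1]\to X$ is a geodesic of length $\ell$, then the function $t\mapsto d^2(x,\gamma(t))-t^2\ell^2$ is concave. Also, the hinge comparison holds:
$$d^2(x,y)\le d^2(z,x)+d^2(z,y)-2\ip{\log_zx}{\log_zy}.$$
\item[(A2)] If $z$ is an interior point of a geodesic and $e^+,e^-\in T_z$ are its two unit directions, then $\ip v{e^+}+\ip v{e^-}=0$ for all $v\in T_z$.
\item[(A3)] (Lang--Schroeder \cite{LS}, Sturm \cite{SturmLB}.) For $v_i\in T_z$ and $w_i\ge0$ we have $\sum_{i,j}w_iw_j\ip{v_i}{v_j}\ge0$.
\item[(A4)] The function $\Psi=\Psi_\mu$ is locally Lipschitz and semiconcave. Its derivatives along geodesics from $z$ extend to a positively homogeneous Lipschitz function $\partial_z\Psi:T_z\to\R$. There is a vector $g=\nabla_z\Psi\in T_z$, the \emph{gradient}, such that
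$$\partial_z\Psi(v)\le\ip gv\ \text{ for all }v\in T_z,\qquad \partial_z\Psi(g)=|g|^2.$$
\end{enumerate}

We record two consequences of the hinge comparison. First,
\begin{equation}\label{FirstVar}
\partial_z\Psi_\mu(v)\le-2\int\ip{\log_zx}{v}\,d\mu(x).
\end{equation}
Second, fix a geodesic from $p$ to $q$, and let $e=\log_pq$ and $e'=\log_qp$ be tangent to it. If $z$ is its midpoint, then $d^2(x,y)\le2d^2(x,z)+2d^2(z,y)$. The hinge comparison at $p$ and at $q$ now gives
\begin{equation}\label{TwoHinge}
\begin{split}
d^2(x,y)\le{}& d^2(p,q)-2\ip{\log_px}{e}-2\ip{\log_qy}{e'}\\
&+2d^2(p,x)+2d^2(q,y).
\end{split}
\end{equation}

An Alexandrov space embeds isometrically into its ultrapower, which is a geodesic Alexandrov space \cite{AKP}. So it suffices to prove Theorem \ref{Main} for ultrapowers, and \emph{in Sections \ref{SecEven}--\ref{SecThree} we assume that $X$ is an ultrapower of an Alexandrov space}. This class is closed under rescaling and finite products, and it contains $\R$.

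In such a space every function $z\mapsto F(d(x_1,z),\dots,d(x_n,z))$, with $F$ continuous and tending to $+\infty$ at infinity, attains its minimum. Indeed, represent the $x_i$ by sequences $(x_i^j)_j$, choose a $1/j$-minimizer of the $j$th function, and take the ultralimit. In particular, barycenters exist. All other minima below exist for the same reason, applied to $X$ or to $X^S$.

\begin{notation}
For a finitely supported probability measure $\mu$, a point $p$ and $\lambda\ge0$ put
$$\Delta_\lambda(\mu,p)=\Psi_\mu(p)-\min_z\big(\Psi_\mu(z)+\lambda d^2(p,z)\big)\ge0.$$
\end{notation}

Minimizing separately at each state, we get from \eqref{EPsi} that
\begin{equation}\label{EDelta}
\E\Delta_\lambda\big(\mu^f_{Z_0},h(Z_0)\big)=\max_{k:S\to X}\big(\EE_1(f,h)-\EE_1(f,k)-\lambda\dd^2(h,k)\big).
\end{equation}

\section{Barycenters and even times}\label{SecEven}

The first lemma is known; see Ohta \cite{OhtaBar} and Le Gouic, Paris, Rigollet and Stromme \cite{LPRS}. We include the short proof.

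\begin{lemma}\label{Bar}
Let $z$ be a barycenter of $\mu=\sum_iw_i\delta_{x_i}$, where the points $x_i$ may repeat, and let $w=\sum_iw_i$. Then
\begin{enumerate}
\item $\sum_iw_i\ip{\log_zx_i}v=0$ for every $v\in T_z$ and every choice of the geodesics;
\item $\Psi_\mu(y)\le\Psi_\mu(z)+w\,d^2(z,y)$ for every $y\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L(v)$ be the sum in (1). Since $\partial_z\Psi_\mu\ge0$, inequality \eqref{FirstVar} gives $L\le0$ on $T_z$. By (A3), for $\ee>0$,
$$0\le\sum_jw_jL(\log_zx_j)+2\ee L(v)+\ee^2|v|^2\le2\ee L(v)+\ee^2|v|^2.$$
Hence $L(v)\ge0$, which proves (1). Claim (2) follows from (1) and the hinge comparison.
\end{proof}

\begin{lemma}\label{Lip}
Let $\mu$ have total mass $w>0$. Then the function $\rho=\sqrt{(\Psi_\mu-\min\Psi_\mu)/w}$ is $1$-Lipschitz. Consequently, $\partial_z\Psi_\mu$ is Lipschitz on $T_z$ with constant $2\sqrt{w(\Psi_\mu(z)-\min\Psi_\mu)}$.
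\end{lemma}

\begin{proof}
We may assume that $w=1$. Fix $y$, let $z$ minimize $\rho+d(y,\cdot)$, and put $r=d(y,z)$. It is enough to show that $\rho(y)\le\rho(z)+r$. This is trivial if $r=0$, and it follows from Lemma \ref{Bar}(2) if $\rho(z)=0$.

Otherwise put $\alpha=\rho(z)/r$. We have
$$\rho^2+\alpha d^2(y,\cdot)\ge\frac{\alpha}{1+\alpha}\big(\rho+d(y,\cdot)\big)^2,$$
with equality at $z$. So $z$ is a barycenter of $\mu+\alpha\delta_y$, and Lemma \ref{Bar}(2) yields
$$\rho(y)^2\le\rho(z)^2+\alpha r^2+(1+\alpha)r^2=(\rho(z)+r)^2.$$

For the second claim, note that the Lipschitz constant of $\Psi_\mu$ on the ball $B(z,\ee)$ is at most $2w(\rho(z)+\ee)$. By the hinge comparison, the same constant works for $\partial_z\Psi_\mu$.
\end{proof}

Taking $k=f$ in the next proposition gives Theorem \ref{Main} for even $T$. The freedom to choose $k$ will be needed later.

\begin{proposition}\label{Even}
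For all maps $f,k:S\to X$ and all $n\in\N$,
$$\EE_{2n}(f,f)\le2n\,\EE_1(f,k).$$
\end{proposition}

\begin{proof}
Put $f_0=f$, and let $f_{j+1}(s)$ be a barycenter of $\mu_s^{f_j}$. By \eqref{EPsi}, the map $f_{j+1}$ minimizes $\EE_1(f_j,\cdot)$. Hence the numbers $V_j=\EE_1(f_j,f_{j+1})$ satisfy
$$V_0\le\EE_1(f,k),\qquad V_j\le\EE_1(f_j,f_{j-1})=V_{j-1}\quad(j\ge1).$$

Let $h:S\to X$ be any map and let $t\ge0$. Given $(Z_0,Z_t)$, the point $f_j(Z_{t+1})$ has law $\mu^{f_j}_{Z_t}$. So Lemma \ref{Bar}(2), applied with $y=h(Z_0)$, gives
$$\EE_{t+1}(h,f_j)\le\EE_t(h,f_{j+1})+V_j.$$
We apply this $n$ times with $h=f$, exchange the arguments, and apply it $n$ times with $h=f_n$:
$$\EE_{2n}(f,f)\le\EE_n(f_n,f)+\sum_{j<n}V_j\le\EE_0(f_n,f_n)+2\sum_{j<n}V_j.$$
The right-hand side is at most $2n\,\EE_1(f,k)$.
\end{proof}

\section{A bipolar inequality}\label{SecBip}

We start with a lemma on convex functions of one variable. It will be used to choose a good point on a geodesic.

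\begin{lemma}\label{OneVar}
Let $a,b>0$. Let $D_1,D_2$ be nonnegative convex Lipschitz functions on $[0,1]$ with $D_1(0)=D_2(1)=0$. For almost every $t$ put
\begin{align*}
G_1&=tD_1'-D_1,& L_1&=D_1+(1-t)D_1',\\
G_2&=-(1-t)D_2'-D_2,& L_2&=D_2-tD_2'.
\end{align*}
Then $G_1,G_2\ge0$ and
$$\operatorname*{ess\,inf}_{t\in(0,1)}\Big(2\big(a+\sqrt{2G_1}\big)\sqrt{b^2+G_2}-L_1-L_2\Big)\le4ab.$$
\end{lemma}

\begin{proof}
Convexity gives $G_1,G_2\ge0$. Put $\sigma=a/(2b)$, and regard all functions as functions of $y\in(0,\infty)$, where $\sigma y=t/(1-t)$. We will show that the average of the expression in question with respect to the probability measure $ye^{-y}dy$ is at most $4ab$.

Direct computation gives
\begin{align*}
L_1&=\frac{G_1}{\sigma y}+\frac{D_1}t,& \frac d{dy}\frac{D_1}t&=\frac{G_1}{\sigma y^2},\\
L_2&=\sigma yG_2+\frac{D_2}{1-t},& \frac d{dy}\frac{D_2}{1-t}&=-\sigma G_2.
\end{align*}
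Since $D_1,D_2\ge0$, it follows that
$$\frac{D_1}t\ge\frac1\sigma\int_0^y\frac{G_1(u)}{u^2}\,du,\qquad \frac{D_2}{1-t}\ge\sigma\int_y^\infty G_2(u)\,du.$$
Changing the order of integration, we obtain
\begin{align}
\int_0^\infty L_1\,ye^{-y}dy&\ge\frac1\sigma\int_0^\infty G_1\,\frac{1+y+y^2}{y^2}\,e^{-y}dy,\label{Lone}\\
\int_0^\infty L_2\,ye^{-y}dy&\ge\sigma\int_0^\infty G_2\,(y^2+e^y-1-y)\,e^{-y}dy.\label{Ltwo}
\end{align}

Put $Q=\sqrt{b^2+G_2}$. The inequality of arithmetic and geometric means gives
\begin{align*}
2aQ&\le\frac{2(2+y)}{3y}\,ab+\frac{3\sigma y}{2+y}\,Q^2,\\
2\sqrt{2G_1}\,Q&\le\frac{1+y+y^2}{\sigma y^3}\,G_1+\frac{2\sigma y^3}{1+y+y^2}\,Q^2.
\end{align*}
The total coefficient of $Q^2$ on the right is $\sigma y\,w(y)$, where
$$w(y)=\frac3{2+y}+\frac{2y^2}{1+y+y^2}.$$
We claim that for $y\ge0$
\begin{equation}\label{wBounds}
w(y)\le\frac32+\frac y6+\frac{y^2}{24}\qquad\text{and}\qquad w(y)\le2+\frac{y-3}{16}.
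\end{equation}
Indeed, with $\Pi=(2+y)(1+y+y^2)$ we have
\begin{align*}
24\Pi\Big(\frac32+\frac y6+\frac{y^2}{24}-w\Big)&=y^2(y-1)^2(y+9)+y(20y^2-55y+44),\\
16\Pi\Big(2+\frac{y-3}{16}-w\Big)&=y(y-3)^2(y+6)+(5y^2-13y+10),
\end{align*}
and both quadratic trinomials have negative discriminants.

Now add the two estimates and integrate against $ye^{-y}dy$. The term with $G_1$ is bounded by the integral of $L_1$, by \eqref{Lone}. The first inequality in \eqref{wBounds} implies $y^2w\le y^2+e^y-1-y$. So the term with $G_2$ is bounded by the integral of $L_2$, by \eqref{Ltwo}. Since $\sigma b^2=ab/2$, the remaining terms equal
$$\frac{2ab}3\int_0^\infty(2+y)e^{-y}dy+\frac{ab}2\int_0^\infty w(y)\,y^2e^{-y}dy.$$
The first integral equals $3$. The second is at most $4$, by the second inequality in \eqref{wBounds} and the identity $\int_0^\infty(y-3)y^2e^{-y}dy=0$. So the total is at most $4ab$.
\end{proof}

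In a Hilbert space the next proposition holds with $2ab$ in place of $4ab$, by expanding the square.

\begin{proposition}\label{Bipolar}
Let $\mu,\nu$ be finitely supported probability measures on $X$, and let $\gamma$ be a geodesic from $p$ to $q$. Let these objects depend on a random parameter that takes finitely many values. Let $e=\log_pq$ and $e'=\log_qp$ be tangent to $\gamma$. Suppose that numbers $a,b\ge0$ satisfy one of the following conditions:
\begin{enumerate}
\item $\E\Delta_{1+\ee}(\mu,p)\le a^2/\ee$ for all $\ee>0$, and $\E\Delta_0(\nu,q)\le b^2$;
\item $\E\Delta_{\ee}(\mu,p)\le a^2/\ee$ for all $\ee>0$, and $\E\Delta_1(\nu,q)\le b^2/2$.
\end{enumerate}
Then
\begin{align*}
\E\iint d^2(x,y)\,d\mu(x)\,d\nu(y)\le{}&\E\big[\Psi_\mu(p)+\Psi_\nu(q)+d^2(p,q)\big]\\
&+\E\big[\partial_p\Psi_\mu(e)+\partial_q\Psi_\nu(e')\big]+4ab.
\end{align*}
\end{proposition}

\begin{proof}
\emph{Step 1: Reductions.} Take a product of copies of $X$, one for each value of the parameter, with squared distances weighted by the probabilities. Equip it with the product measures and the product geodesic. Each expectation in the statement then becomes the corresponding quantity in the product. So we may assume that nothing is random.

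We may also assume that $\ell=d(p,q)>0$. To arrange this, pass to $X\times\R$ and put $\mu,p$ at height $0$ and $\nu,q$ at height $1$. This preserves the assumptions and adds $1$ to both sides. Finally, by continuity we may assume that $a,b>0$.

Parametrize $\gamma$ by $[0,1]$. Put $\beta_1=\partial_p\Psi_\mu(e)$ and $\beta_2=\partial_q\Psi_\nu(e')$, and define $D_1,D_2$ by
\begin{equation}\label{DefD}
\begin{aligned}
\Psi_\mu(\gamma(t))&=\Psi_\mu(p)+t\beta_1+t^2\ell^2-D_1(t),\\
\Psi_\nu(\gamma(t))&=\Psi_\nu(q)+(1-t)\beta_2+(1-t)^2\ell^2-D_2(t).
\end{aligned}
\end{equation}
By (A1), these functions satisfy the assumptions of Lemma \ref{OneVar}, whose notation we keep. Fix $t\in(0,1)$ at which both are differentiable, and put $z=\gamma(t)$. The derivatives of $\Psi_\mu$ and $\Psi_\nu$ along $\gamma$ at $z$, with respect to arc length, are
\begin{equation}\label{Slopes}
s_1=2t\ell+\frac{\alpha_1}\ell,\qquad s_2=-2(1-t)\ell-\frac{\alpha_2}\ell,
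\end{equation}
where $\alpha_1=\beta_1-D_1'(t)$ and $\alpha_2=\beta_2+D_2'(t)$.

\emph{Step 2: Derivatives transversal to $\gamma$.} Let $u\in T_z$ be the unit direction of $\gamma$ towards $q$. For $v\in T_z$ put $\xi(v)=\ip vu$ and $|v|_\perp=\sqrt{|v|^2-\xi(v)^2}$. For $x<0$ let $xu$ denote the vector of length $|x|$ directed along $\gamma$ towards $p$. By (A2),
$$|v-xu|^2=(x-\xi(v))^2+|v|_\perp^2\qquad\text{for all }x\in\R.$$
Suppose that $F:T_z\to\R$ is $\Lambda$-Lipschitz and $F(xu)=sx$ for all $x\in\R$. Then $|F(v)-sx|\le\Lambda|v-xu|$, and optimizing over $x$ gives
\begin{equation}\label{Perp}
|F(v)-s\,\xi(v)|\le\sqrt{\Lambda^2-s^2}\,|v|_\perp.
\end{equation}
In particular, the differential of $d^2(p,\cdot)$ at $z$ is $2t\ell\,\xi$, since in this case we can take $\Lambda=s=2t\ell$.

Let $P_1,P_2\ge0$ be the least numbers such that for all $v\in T_z$
\begin{equation}\label{DefP}
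\begin{aligned}
|\partial_z\Psi_\mu(v)-s_1\xi(v)|&\le2P_1|v|_\perp,\\
|\partial_z\Psi_\nu(v)-s_2\xi(v)|&\le2P_2|v|_\perp.
\end{aligned}
\end{equation}
To bound $P_1$, fix $\lambda\ge0$, put $w=1+\lambda$, and consider $N=\Psi_\mu+\lambda d^2(p,\cdot)$. Its derivative along $\gamma$ at $z$ is $s=2wt\ell+\alpha_1/\ell$, and $\partial_zN-s\xi=\partial_z\Psi_\mu-s_1\xi$. Lemma \ref{Lip}, \eqref{Perp} and \eqref{DefD} give
\begin{align*}
P_1^2&\le w\big(N(z)-\min N\big)-\frac{s^2}4\\
&=w\big(\Delta_\lambda(\mu,p)+t\beta_1+wt^2\ell^2-D_1\big)-w^2t^2\ell^2-wt\alpha_1-\frac{\alpha_1^2}{4\ell^2}\\
&=w\big(\Delta_\lambda(\mu,p)+G_1\big)-\frac{\alpha_1^2}{4\ell^2}.
\end{align*}
The same argument applies to $\nu$ and the reversed geodesic. Thus the numbers $R_i=\sqrt{P_i^2+\alpha_i^2/(4\ell^2)}$ satisfy, for every $\lambda\ge0$,
\begin{equation}\label{RBound}
R_1^2\le(1+\lambda)\big(\Delta_\lambda(\mu,p)+G_1\big),\qquad R_2^2\le(1+\lambda)\big(\Delta_\lambda(\nu,q)+G_2\big).
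\end{equation}

\emph{Step 3: Comparison at $z$.} Let $g=\nabla_z\Psi_\mu$. Applying (A4) to the two directions of $\gamma$, we get $\xi(g)=s_1$. Therefore
$$|g|_\perp^2=\partial_z\Psi_\mu(g)-s_1\xi(g)\le2P_1|g|_\perp,$$
so $|g|_\perp\le2P_1$. By (A1) and (A4), for every $y\in X$,
$$\Psi_\mu(y)\le\Psi_\mu(z)+\ip g{\log_zy}+d^2(z,y).$$
Integrate this against $\nu$, and use \eqref{FirstVar} and \eqref{DefP}:
\begin{align*}
\iint d^2\,d\mu\,d\nu&\le\Psi_\mu(z)+\Psi_\nu(z)-\tfrac12\partial_z\Psi_\nu(g)\\
&\le\Psi_\mu(z)+\Psi_\nu(z)-\tfrac12s_1s_2+2P_1P_2.
\end{align*}
By \eqref{Slopes},
$$-\tfrac12s_1s_2=2t(1-t)\ell^2+(1-t)\alpha_1+t\alpha_2+\frac{\alpha_1\alpha_2}{2\ell^2},$$
and the Cauchy--Schwarz inequality gives $2P_1P_2+\alpha_1\alpha_2/(2\ell^2)\le2R_1R_2$. Substituting \eqref{DefD}, we arrive at
\begin{equation}\label{AtZ}
\begin{split}
\iint d^2\,d\mu\,d\nu\le{}&\Psi_\mu(p)+\Psi_\nu(q)+\ell^2+\beta_1+\beta_2\\
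&+2R_1R_2-L_1-L_2.
\end{split}
\end{equation}

\emph{Step 4: Choice of $t$.} Under condition (1), the bounds \eqref{RBound} give
$$R_1^2\le\inf_{\ee>0}(2+\ee)\Big(\frac{a^2}\ee+G_1\Big)=\big(a+\sqrt{2G_1}\big)^2,\qquad R_2^2\le b^2+G_2.$$
Since \eqref{AtZ} holds for almost every $t$, the claim follows from Lemma \ref{OneVar}.

Under condition (2) we get in the same way $R_1\le a+\sqrt{G_1}$ and $R_2^2\le b^2+2G_2$. Hence
$$R_1R_2\le\big(\sqrt2\,a+\sqrt{2G_1}\big)\sqrt{b^2/2+G_2},$$
and we apply Lemma \ref{OneVar} to the numbers $\sqrt2\,a$ and $b/\sqrt2$.
\end{proof}

\section{Proximal maps and odd times}\label{SecOdd}

In this section and the next one we fix a chain and a map $f:S\to X$.

\begin{definition}
Let $0<\lambda\le1$. A map $h:S\to X$ is \emph{$\lambda$-proximal} if it minimizes $\EE_1(f,\cdot)+\lambda\dd^2(f,\cdot)$. By \eqref{EPsi}, this means that $h(s)$ is a barycenter of $\mu_s^f+\lambda\delta_{f(s)}$ for every $s\in S$.
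\end{definition}

\begin{notation}\label{NotProx}
Let $h$ be $\lambda$-proximal. For each $s$ fix a geodesic $t\mapsto h_t(s)$ with $h_0(s)=f(s)$ and $h_1(s)=h(s)$. Let $v_s=\log_{h(s)}f(s)$ be tangent to it. Put
$$r=\dd(f,h),\qquad c=\lambda r,\qquad\tau=\frac{r-c}2,\qquad m=h_{(1+\lambda)/2}.$$
Thus $m$ is a midpoint of $h$ and $h_\lambda$, at distance $\tau$ from both, and $\E|v_{Z_0}|^2=r^2$.
\end{notation}

Lemma \ref{Bar}(1) and \eqref{FirstVar} show that for every $v\in T_{h(s)}$
\begin{equation}\label{Euler}
\begin{gathered}
\int\ip{\log_{h(s)}x}v\,d\mu_s^f(x)=-\lambda\ip{v_s}v,\\
\partial_{h(s)}\Psi_{\mu_s^f}(v)\le2\lambda\ip{v_s}v.
\end{gathered}
\end{equation}

The next lemma reduces an odd time to the preceding even time.

\begin{lemma}\label{Sym}
Let $h$ be $\lambda$-proximal and let $T\ge3$ be odd. Then for every map $k:S\to X$,
$$\EE_T(f,f)\le\EE_1(f,h)+(T-1)\,\EE_1(m,k)+5c^2+8c\tau+4\tau^2.$$
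\end{lemma}

\begin{proof}
Put $n=T-1$ and $(s,s')=(Z_1,Z_T)$. We apply Proposition \ref{Bipolar} with the random parameter $(s,s')$ and
$$\mu=\mu_s^f,\qquad\nu=\delta_{f(s')},\qquad p=h(s),\qquad q=h_\lambda(s').$$
If $\lambda=1$, we choose the geodesics from $p$ to $q$ so that exchanging $s$ and $s'$ reverses the geodesic. Given $(s,s')$, the point $f(Z_0)$ has law $\mu$. So the left-hand side in Proposition \ref{Bipolar} is $\EE_T(f,f)$.

Let us check condition (1) with $a=b=c$. We have $\E\Delta_0(\nu,q)=\dd^2(f,h_\lambda)=c^2$. If $h':S\to X$ is any map and $\rho=\dd(h,h')$, then
$$\EE_1(f,h)-\EE_1(f,h')\le\lambda\big((r+\rho)^2-r^2\big)\le2c\rho+\rho^2.$$
By \eqref{EDelta}, this gives $\E\Delta_{1+\ee}(\mu,p)\le\max_\rho(2c\rho-\ee\rho^2)=c^2/\ee$.

Let $v'=\log_qf(s')$ be tangent to the geodesic $t\mapsto h_t(s')$. We estimate the two differentials in Proposition \ref{Bipolar} by \eqref{Euler} and \eqref{FirstVar}. Since $\E\Psi_\nu(q)=c^2$, we obtain
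\begin{equation}\label{SymOne}
\EE_T(f,f)\le\EE_1(f,h)+\EE_n(h,h_\lambda)+5c^2+\Sigma,
\end{equation}
where $\Sigma=2\,\E\big[\lambda\ip{v_s}e-\ip{v'}{e'}\big]$.

We claim that $\Sigma\le8c\tau$. If $\lambda=1$, then $v'=v_{s'}$, and $\Sigma=0$ because $(s,s')$ and $(s',s)$ have the same law. Let $\lambda<1$, and apply \eqref{TwoHinge} to $x=h_\lambda(s)$ and $y=h(s')$. Here $\log_px=(1-\lambda)v_s$, and (A2) gives
$$\ip{\log_qy}{e'}=-\frac{1-\lambda}\lambda\ip{v'}{e'}.$$
Taking expectations, we get
$$\EE_n(h_\lambda,h)\le\EE_n(h,h_\lambda)-\frac{1-\lambda}\lambda\,\Sigma+4(1-\lambda)^2r^2.$$
As $\EE_n$ is symmetric, $\Sigma\le4\lambda(1-\lambda)r^2=8c\tau$.

Next we use \eqref{TwoHinge} for a geodesic from $m(s)$ to $m(s')$. We apply it once to the pair $h(s),h_\lambda(s')$ and once to the pair $h_\lambda(s),h(s')$, and take the mean of the two inequalities. The scalar products cancel by (A2). Using the symmetry of $\EE_n$ again, we find
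$$\EE_n(h,h_\lambda)\le\EE_n(m,m)+4\tau^2.$$
Since $n$ is even, Proposition \ref{Even} gives $\EE_n(m,m)\le n\,\EE_1(m,k)$. It remains to substitute these estimates into \eqref{SymOne}.
\end{proof}

\begin{proposition}\label{OddLarge}
For every odd $T\ge5$ we have $\EE_T(f,f)\le T\,\EE_1(f,f)$.
\end{proposition}

\begin{proof}
Let $h$ be $1$-proximal, so that $m=h$, $c=r$ and $\tau=0$. Lemma \ref{Sym} with $k=f$ gives
$$\EE_T(f,f)\le T\,\EE_1(f,h)+5r^2\le T\big(\EE_1(f,h)+\dd^2(f,h)\big).$$
By the minimality of $h$, the right-hand side is at most $T\,\EE_1(f,f)$.
\end{proof}

\section{Time three and proof of Theorem \ref{Main}}\label{SecThree}

For $T=3$ the last argument falls short by $2r^2$. We will choose $\lambda$ according to $f$, by minimizing with a penalty that grows only linearly at large distances. Then either Lemma \ref{Sym} applies with a better map $k$, or Proposition \ref{Bipolar} applies directly to the middle step of the walk.

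\begin{proposition}\label{Three}
We have $\EE_3(f,f)\le3\,\EE_1(f,f)$.
\end{proposition}

\begin{proof}
Define $\eta\ge0$ by
\begin{equation}\label{DefEta}
\begin{split}
\frac{\eta^2}2&=\E\Delta_1\big(\mu^f_{Z_0},f(Z_0)\big)\\
&=\EE_1(f,f)-\min_k\big(\EE_1(f,k)+\dd^2(f,k)\big).
\end{split}
\end{equation}
If $\eta=0$, then $f$ itself is $1$-proximal, and the claim is Lemma \ref{Sym} with $h=k=f$. So assume that $\eta>0$. Put $\kappa=\frac34\eta$, and consider the Huber function
$$\varphi(\rho)=\begin{cases}\rho^2,&0\le\rho\le\kappa,\\2\kappa\rho-\kappa^2,&\rho\ge\kappa.\end{cases}$$
Let $h$ minimize $\EE_1(f,\cdot)+\varphi(\dd(f,\cdot))$, and let $r=\dd(f,h)$. Put $\lambda=1$ if $r\le\kappa$, and $\lambda=\kappa/r$ otherwise.

The function $x\mapsto\varphi(\sqrt x)$ is concave and has derivative $\lambda$ at $r^2$. So $\varphi(\rho)-\varphi(r)\le\lambda(\rho^2-r^2)$ for all $\rho\ge0$, and hence $h$ is $\lambda$-proximal. In Notation \ref{NotProx} we have $c=\min\{r,\kappa\}$ and $\varphi(r)=c^2+4c\tau$. Since $\varphi(\rho)\le\rho^2$, the minimality of $h$ and \eqref{DefEta} give
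\begin{equation}\label{Gain}
\EE_1(f,h)\le\EE_1(f,f)-\frac{\eta^2}2-c^2-4c\tau.
\end{equation}

It is enough to find a map $k$ with
\begin{equation}\label{GoodK}
\EE_1(m,k)\le\EE_1(f,h)+2c\tau-2\tau^2.
\end{equation}
Indeed, Lemma \ref{Sym} and \eqref{Gain} then give
$$\EE_3(f,f)\le3\,\EE_1(f,h)+5c^2+12c\tau\le3\,\EE_1(f,f)-\tfrac32\eta^2+2c^2,$$
and $2c^2\le2\kappa^2=\frac98\eta^2$. If $r\le\kappa$, then $\tau=0$ and $m=h$, so \eqref{GoodK} holds for $k=f$. From now on we assume that $r>\kappa$, so that $c=\kappa$.

Put $(s,s')=(Z_1,Z_2)$, $p=h(s)$ and $q=f(s')$. Choose a geodesic $\gamma:[0,1]\to X$ from $p$ to $q$, and let $e=\log_pq$ and $e'=\log_qp$ be tangent to it. We have $\E d^2(p,q)=\EE_1(f,h)$. Given $s$, the point $q$ has law $\mu_s^f$, so \eqref{Euler} gives
\begin{equation}\label{Ve}
\E\ip{v_s}e=-\lambda r^2.
\end{equation}

Let $g\in T_q$ be the gradient of $\Psi_{\mu^f_{s'}}$ at $q$. It depends only on $s'$. Adding $d^2(q,\cdot)$ to a function does not change its differential at $q$. So Lemma \ref{Lip}, applied to $\mu_{s'}^f+\delta_q$, shows that $|g|^2\le8\Delta_1(\mu^f_{s'},q)$. Thus
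\begin{equation}\label{gBound}
\E|g|^2\le4\eta^2.
\end{equation}
We distinguish two cases according to the size of $B=\E\ip g{e'}$.

\emph{Case 1: $B>6\eta\tau$.} We construct a map $k$ satisfying \eqref{GoodK}. Let $z=\gamma(1/3)$. Let $\nu_{s'}$ be the conditional law of $z$ given $s'$, and let $k(s')$ be a barycenter of $\nu_{s'}$. By the triangle inequality,
\begin{equation}\label{Split}
\EE_1(m,k)\le3\,\E d^2(m(s),z)+\tfrac32\,\E d^2(z,k(s')).
\end{equation}
We have $\log_pm(s)=\frac{1-\lambda}2v_s$ and $\log_pz=\frac13e$. So the hinge comparison and \eqref{Ve} give
$$\E d^2(m(s),z)\le\tau^2+\tfrac23c\tau+\tfrac19\EE_1(f,h).$$

Put $V=\Psi_{\nu_{s'}}(q)-\min\Psi_{\nu_{s'}}$. Since $\log_qz=\frac23e'$, inequality \eqref{FirstVar} and Lemma \ref{Lip} give
$$\tfrac43\,\E\big[\ip g{e'}\,\big|\,s'\big]\le-\partial_q\Psi_{\nu_{s'}}(g)\le2\sqrt V\,|g|.$$
Taking expectations and using \eqref{gBound}, we get $B\le3\eta\sqrt{\E V}$. Hence $\E V\ge4\tau^2$, and
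$$\E d^2(z,k(s'))=\E d^2(z,q)-\E V\le\tfrac49\EE_1(f,h)-4\tau^2.$$
Now \eqref{Split} yields $\EE_1(m,k)\le\EE_1(f,h)+2c\tau-3\tau^2$, which implies \eqref{GoodK}.

\emph{Case 2: $B\le6\eta\tau$.} Here we prove the proposition directly, by applying Proposition \ref{Bipolar} to $\mu=\mu_s^f$, $\nu=\mu_{s'}^f$ and $\gamma$. Given $(s,s')$, the points $f(Z_0)$ and $f(Z_3)$ are independent and have laws $\mu$ and $\nu$. So the left-hand side in Proposition \ref{Bipolar} is $\EE_3(f,f)$.

Since $\varphi$ is $2\kappa$-Lipschitz, every map $h':S\to X$ satisfies
$$\EE_1(f,h)-\EE_1(f,h')\le2\kappa\,\dd(h,h').$$
By \eqref{EDelta}, it follows that $\E\Delta_\ee(\mu,p)\le\kappa^2/\ee$. Together with \eqref{DefEta}, this is condition (2) with $a=\kappa$ and $b=\eta$. By \eqref{Euler}, \eqref{Ve} and (A4),
$$\E\partial_p\Psi_\mu(e)\le-2\lambda^2r^2=-2\kappa^2,\qquad\E\partial_q\Psi_\nu(e')\le B\le6\eta\tau.$$
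Thus Proposition \ref{Bipolar} and \eqref{Gain} give
\begin{align*}
\EE_3(f,f)&\le2\,\EE_1(f,h)+\EE_1(f,f)-2\kappa^2+6\eta\tau+4\kappa\eta\\
&\le3\,\EE_1(f,f)-(\eta-2\kappa)^2+(6\eta-8\kappa)\tau.
\end{align*}
The last term vanishes by the choice of $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
As explained in Section \ref{SecPrel}, we may replace $X$ by its ultrapower. The inequality is trivial for $T=1$. Propositions \ref{Even}, \ref{OddLarge} and \ref{Three} cover all other values of $T$.
\end{proof}

\section{Proofs of Corollaries \ref{Char} and \ref{Subm}}\label{SecCor}

\begin{proof}[Proof of Corollary \ref{Char}]
If $X$ has nonnegative curvature, then $M_2(X)=1$ by Theorem \ref{Main}. The converse is the theorem of Ohta and Pichot \cite{OP}: a geodesic metric space with Markov type $2$ constant $1$ has nonnegative curvature.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Subm}]
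By Corollary \ref{Char}, the space $X$ has nonnegative curvature. We recall the standard argument showing that $Y$ is then an Alexandrov space; compare \cite[Section 4.6]{BGP}.

The map $\chi$ is $1$-Lipschitz, and for every $x\in X$ and $y\in Y$ there is a point of $\chi^{-1}(y)$ at distance $d(\chi(x),y)$ from $x$. Lifting pairs of points, and sequences with summable steps, we see that $Y$ is geodesic and complete. Given $y_0,y_1,y_2,y_3\in Y$, choose lifts $x_i$ with $d(x_0,x_i)=d(y_0,y_i)$. Then $d(x_i,x_j)\ge d(y_i,y_j)$, so each comparison angle at $y_0$ is at most the corresponding comparison angle at $x_0$. Hence the three comparison angles at $y_0$ add up to at most $2\pi$. This is the four-point condition for nonnegative curvature, and Theorem \ref{Main} gives $M_2(Y)=1$.
\end{proof}

\end{document}
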